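\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\OA}{OA}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
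\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Torelli groups are not quasi-K\"ahler]{Torelli groups of surfaces and of free groups\\ are not quasi-K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Torelli group of a closed surface of genus $g\ge 2$ is not the fundamental group of a compact K\"ahler manifold, nor of a smooth quasi-projective variety. The same holds for the Torelli group $\IA_n$ of a free group of rank $n\ge 3$. The classical obstructions, coming from formality and from rank one jump loci, are known to vanish for $g\ge 4$. We use instead the germ at the trivial representation of the family of Magnus representations. On a quasi-K\"ahler manifold, this family would be the monodromy of a linear family of logarithmic connections. The monodromy would then be periodic in the parameter, and we show that this is impossible.
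\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\subsection{Quasi-K\"ahler groups and Torelli groups}

A connected complex manifold is \emph{quasi-K\"ahler} if it is obtained from a compact K\"ahler manifold by deleting a (possibly empty) divisor with normal crossings. Compact K\"ahler manifolds and smooth quasi-projective varieties are the basic examples. A problem going back to Serre asks which groups are fundamental groups of such manifolds. We call these groups quasi-K\"ahler.

We solve this problem for two classical families. The \emph{Torelli group} $T_g$ consists of the mapping classes of the closed oriented surface $\Sigma_g$ which act trivially on homology. It is the fundamental group of a complex manifold, the moduli space of curves with a symplectic basis of integral homology. Its analogue for the free group $F_n$ is the kernel $\IA_n$ of $\Aut(F_n)\to\GL_n(\Z)$. We write $\OA_n$ for the quotient of $\IA_n$ by the inner automorphisms.

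\subsection{The classical obstructions}

The first cases are settled by finiteness properties: $T_2$ is not finitely generated \cite{MM}, and $\IA_3$ is not finitely presented \cite{KM}. On the other hand, $T_g$ is finitely generated for $g\ge 3$ by work of Johnson \cite{J83}, and so is $\IA_n$, by a theorem of Magnus.

Hodge theory restricts the Malcev Lie algebra of a quasi-K\"ahler group \cite{Mo}. Hain \cite{H15} used this to show that $T_3$ is not the fundamental group of a \emph{compact} K\"ahler manifold. For $g\ge 4$, however, he proved in \cite{H97,H15} that the Malcev Lie algebra of $T_g$ is quadratically presented, just like that of a compact K\"ahler manifold or of an arrangement complement.

Further restrictions concern the positive-dimensional components of the rank one jump loci \cite{Ar,DPS}. These give nothing near the origin, because the first resonance variety is $\{0\}$ for $T_g$ when $g\ge 4$ \cite{DP}, and for $\OA_n$ when $n\ge 4$ \cite{PS}. As far as we know, Serre's problem has remained open for these groups, even in the compact case.

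\subsection{Main results}

Our first result, which is proved in \S\ref{sect:proofs}, gives a complete answer.

\begin{theorem}\label{thm:main}
The Torelli group $T_g$ is quasi-K\"ahler if and only if $g\le 1$. Each of the groups $\IA_n$ and $\OA_n$ is quasi-K\"ahler if and only if $n\le 2$.
\end{theorem}

In particular, the Torelli space of genus $g\ge 2$ does not have the homotopy type of a smooth quasi-projective variety. For $g\ge 3$ and $n\ge 4$, the proof does not depend on whether the groups are finitely presented. It also applies to certain subgroups and extensions.

\begin{theorem}\label{thm:ext}
Let $T=T_g$ with $g\ge 4$, or $T=\OA_n$ with $n\ge 4$. Let $\Gamma\subseteq T$ be a subgroup of finite index with $b_1(\Gamma)=b_1(T)$, and let
\begin{equation}\label{eq:ext}
1\longrightarrow N\longrightarrow G\longrightarrow \Gamma\longrightarrow 1
\end{equation}
be an extension for which $H_1(N,\Q)\to H_1(G,\Q)$ is injective. Then $G$ is not quasi-K\"ahler.
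\end{theorem}

\begin{corollary}\label{cor:ext}
For $g\ge 4$, none of the following groups is quasi-K\"ahler.
\begin{enumerate}
\item The preimage of $T_g$ in the pure mapping class group of a genus $g$ surface with any number of punctures and boundary components.
\item A subgroup of finite index in $T_g$ which contains the Johnson kernel.
\item The direct product of $T_g$ with an arbitrary group.
\end{enumerate}
\end{corollary}

\subsection{A periodicity obstruction}

Let $\pi$ be the surface group or the free group, and set $H=H^1(\pi,\C)$. For each character $\chi\ne 1$ of $\pi$, the Torelli group acts projectively on $H^1(\pi,\C_\chi)$. These are the \emph{Magnus representations} $\rho_\chi$; see \cite{Ba,Mr}. As $\eps\to 0$, the representation $\rho_{\exp(\eps v)}$ tends to the trivial one, and its first-order term is a flat connection $\theta_v$, linear in $v\in H$.

We show that the $\theta_v$ have no deformations other than the obvious ones. On a quasi-K\"ahler manifold, this has two consequences. First, each $\theta_v$ is represented by a matrix of logarithmic $1$-forms. Second, its monodromy $\mu_v$ is again a Magnus representation, for $v$ in an open set. A growth estimate then shows that the character of $\Ad\mu_v$ has a period $v_0\ne 0$. But the vector bundle on which $\Ad\mu_v$ acts is trivial near $v_0$, and is not trivial on any punctured neighborhood of $0$. The resulting obstruction is Theorem \ref{thm:obs}.

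Several ingredients have a history. The comparison between germs of representation varieties and flat connections is due to Goldman and Millson \cite{GM}; see also \cite{DPS}. We need only an elementary case of it. The realization of representations near the trivial one by logarithmic connections was studied by Hain \cite{H86}. The principle that a Hodge structure must act by symmetries of the cup product was exploited by Carlson--Toledo \cite{CT} and Voisin \cite{Vo}.

\section{Flat connections and germs of representations}

\subsection{Flat connections}\label{subsec:flat}

Homology and cohomology have coefficients in $\C$, unless otherwise indicated. Let $G$ be a finitely generated group, with lower central series $G=G_1\supseteq G_2\supseteq\cdots$, and let $\gr(G)=\bigoplus_k (G_k/G_{k+1})\otimes\C$. We denote by $R(G)$ the kernel of the bracket $\Lambda^2H_1(G)\to\gr_2(G)$. By \cite{S75}, this is also the image of the map $H_2(G)\to\Lambda^2H_1(G)$ dual to the cup product.

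A linear map $\theta\colon H_1(G)\to\fsl_m$ is a \emph{flat connection} if $\sum[\theta x_i,\theta y_i]=0$ whenever $\sum x_i\wedge y_i\in R(G)$. The Zariski tangent space to these equations at $\theta$ is the space $Z(G,\theta)$ of linear maps $\delta\colon H_1(G)\to\fsl_m$ such that
\begin{equation}\label{eq:tan}
\sum\bigl([\theta x_i,\delta y_i]+[\delta x_i,\theta y_i]\bigr)=0
\quad\text{whenever}\quad \sum x_i\wedge y_i\in R(G).
\end{equation}
If $D\in\End H_1(G)$, acting as a derivation, preserves $R(G)$, then $\theta\circ D\in Z(G,\theta)$.

Let $\rho_\eps\colon G\to\PGL_m$ be a holomorphic family of representations with $\rho_0=1$. Its \emph{first-order term} is the linear map $\theta$ defined by $\log\rho_\eps(\gamma)=\eps\,\theta[\gamma]+O(\eps^2)$. By the Campbell--Hausdorff formula, $\theta$ extends to a Lie algebra map $\gr(G)\to\fsl_m$, with
\begin{equation}\label{eq:bch}
\log\rho_\eps(\gamma)=\eps^k\,\theta[\gamma]+O(\eps^{k+1})\quad\text{for $\gamma\in G_k$}.
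\end{equation}
In particular, $\theta$ is flat.

\subsection{From first-order terms to families}

A sufficiently large family is determined by its first-order terms, up to reparametrization.

\begin{lemma}\label{lem:germ}
Let $(S,s_0)$ be a germ of complex manifold. Let $\rho_{\eps,s}$ and $\rho'_{\eps,s}$ be holomorphic families of representations $G\to\PGL_m$, trivial for $\eps=0$, with the same first-order terms $\theta_s$. Suppose that $s\mapsto\theta_s$ is an immersion, and that $\dim Z(G,\theta_{s_0})\le\dim S$. Then $\rho'_{\eps,s}=\rho_{\eps,h(\eps,s)}$ near $(0,s_0)$, for a holomorphic map $h$ with $h(0,s)=s$.
\end{lemma}

\begin{proof}
Choose generators $\gamma_1,\dots,\gamma_k$ of $G$, the first $b$ of which form a basis of $H_1(G)$. For each $j>b$, choose a relation expressing a positive power of $\gamma_j$ as a word in $\gamma_1,\dots,\gamma_b$, times a product of commutators. Choose also finitely many relations expressing products $\prod_{i<j\le b}[\gamma_i,\gamma_j]^{n_{ij}}$ as products of triple commutators, in such a way that the elements $\sum n_{ij}[\gamma_i]\wedge[\gamma_j]$ span $R(G)$.

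Substitute $\exp(\eps X_i)$ for $\gamma_i$ in the corresponding relators, and take logarithms. Divide by $\eps$ for relators of the first kind, and by $\eps^2$ for those of the second kind. This gives holomorphic equations in $(\eps,X)$. For $\eps=0$, they say that $X$ defines a linear map on $H_1(G)$, and that this map is flat. Thus, near $(0,\theta_{s_0})$, their zero set lies in a submanifold of dimension at most $\dim S+1$.

The family $\rho$ gives an immersion $(\eps,s)\mapsto(\eps,X)$ into this zero set, which must therefore be a local isomorphism onto it. The family $\rho'$ gives another map into the zero set, and the claim follows.
\end{proof}

\subsection{Logarithmic connections}\label{subsec:log}

Let $M$ be a quasi-K\"ahler manifold, with a fixed compactification, and let $G=\pi_1(M)$. This group is finitely presented. We will use the following facts from mixed Hodge theory \cite{De,Fu}.
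\begin{enumerate}
\item The algebra $H^*(M)$ is bigraded, and $H^1(M)=I^{1,0}\oplus I^{0,1}\oplus I^{1,1}$. Complex conjugation exchanges $I^{1,0}$ and $I^{0,1}$.
\item Global logarithmic forms are closed and inject into $H^*(M)$. The logarithmic $1$-forms represent $I^{1,0}\oplus I^{1,1}$.
\end{enumerate}

Let $\theta\in I^{1,1}\otimes\fsl_m$ be a flat connection, viewed as a matrix of logarithmic $1$-forms. The logarithmic form $\theta\wedge\theta$ vanishes in cohomology, hence it vanishes. Therefore the series of iterated integrals
\begin{equation}\label{eq:mon}
\mu(\gamma)=1+\int_\gamma\theta+\int_\gamma\theta\theta+\cdots
\end{equation}
defines a representation $\mu\colon G\to\SL_m$, the \emph{monodromy} of $\theta$; see \cite{Ch}. It depends holomorphically on $\theta$, commutes with conjugation, and satisfies
\begin{equation}\label{eq:growth}
\|\mu(\gamma)\|\le\exp(C_\gamma\|\theta\|).
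\end{equation}

\section{An obstruction to being quasi-K\"ahler}

\subsection{Rigid Magnus systems}

Let $T$ be a finitely generated group, and set $V=H_1(T)$. Let $H=\C^n$ with $n\ge 3$, and let $\exp\colon H\to(\C^\times)^n$ be the exponential map. For a vector bundle $\cE$ on $\PP(H)$ and a vector $v\ne 0$, we write $E_v$ for the fiber over $[v]$.

\begin{definition}\label{def:sys}
A \emph{Magnus system} on $T$ consists of
\begin{itemize}
\item a holomorphic vector bundle $\cE$ of rank $m$ on $\PP(H)$;
\item an injective linear map $V\to H^0(\PP(H),\fsl(\cE)(1))$, viewed as a family of maps $\theta_v\colon V\to\fsl(E_v)$ with $\theta_{cv}=c\,\theta_v$;
\item a holomorphic family of projective representations $\rho_\chi$ of $T$, on the fibers of a rank $m$ bundle over $(\C^\times)^n\setminus\{1\}$.
\end{itemize}
These data must satisfy the following conditions.
\begin{enumerate}
\item[(M1)] $H^0(\PP(H),\fsl(\cE))=0$, and $\theta_v(V)$ generates the Lie algebra $\fsl(E_v)$ for every $v\ne 0$.
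\item[(M2)] Locally in $v\ne 0$, and in suitable frames, the family $\rho_{\exp(\eps v)}$ extends holomorphically to $\eps=0$, where it is trivial, with first-order term $\theta_v$.
\item[(M3)] For each coordinate $\chi_i$ of $\chi$, there is $\phi_i\in T$ such that $\rho_\chi(\phi_i)$ is represented by a matrix with characteristic polynomial $(t-\chi_i)^r(t-1)^{m-r}$, where $0<r<m/2$.
\end{enumerate}
By (M2), each $\theta_v$ is flat. The system is \emph{rigid} if, moreover:
\begin{enumerate}
\item[(M4)] In local frames, the map $(a,v)\mapsto a\theta_va^{-1}$, with $a\in\PGL_m$, is an immersion, and $\dim Z(T,\theta_v)\le m^2-1+n$.
\item[(M5)] If $D\in\End V$ is an idempotent such that $\theta_v\circ D\in Z(T,\theta_v)$ for all $v\ne 0$, then $D=0$ or $D=\id$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:obs}
Suppose $T$ carries a rigid Magnus system. Let $\Gamma\subseteq T$ be a subgroup of finite index with $b_1(\Gamma)=b_1(T)$, and let $G$ be an extension \eqref{eq:ext} for which $H_1(N,\Q)\to H_1(G,\Q)$ is injective. Then $G$ is not quasi-K\"ahler.
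\end{theorem}

For the rest of this section, we assume to the contrary that $G=\pi_1(M)$, with $M$ quasi-K\"ahler. We have $H_1(\Gamma)=V$, and the kernel $K$ of the surjection $H_1(G)\to V$ is the image of $H_1(N)$. We pull back $\theta_v$ and $\rho_\chi$ to $G$, keeping the same notation.

\subsection{The Hodge type}

\begin{lemma}\label{lem:pull}
Every $\delta\in Z(G,\theta_v)$ vanishes on $K$ and induces an element of $Z(T,\theta_v)$.
\end{lemma}

\begin{proof}
For $\gamma\in G$ and $\nu\in N$, the commutator $[\gamma,\nu]\in N$ vanishes in $H_1(G,\Q)$, hence in $H_1(N,\Q)$. So a power of it lies in $[N,N]$, and consequently
\[
H_1(G)\wedge K\subseteq R(G)+\Lambda^2K.
\]
Since $\theta_v(K)=0$, equation \eqref{eq:tan} shows that $\delta(K)$ commutes with $\theta_v(V)$. By (M1), we get $\delta(K)=0$.

The map $H_2(G)\to H_2(\Gamma)$ is onto, by the five-term exact sequence. The map $H_2(\Gamma)\to H_2(T)$ is onto, by transfer. Thus $R(G)$ maps onto $R(T)$, which proves the second claim.
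\end{proof}

\begin{lemma}\label{lem:tate}
The subspace $V^*\subseteq H^1(M)$ is contained in $I^{1,1}$.
\end{lemma}

\begin{proof}
Multiplication by $p$ in bidegree $(p,q)$ is a derivation of $H^*(M)$. Its transpose on $H_1(G)$ is therefore an idempotent $D$ which preserves $R(G)$. Hence $\theta_v\circ D\in Z(G,\theta_v)$ for all $v$. The common kernel of the $\theta_v$ is $K$, so $D(K)\subseteq K$ by Lemma \ref{lem:pull}. By the same lemma and (M5), the map induced by $D$ on $V$ is a scalar.

The same applies to multiplication by $q$. Thus $V^*$ lies in a single summand $I^{p,q}$. As $V^*$ is nonzero and stable under conjugation, this summand is $I^{1,1}$.
\end{proof}

By \S\ref{subsec:log}, each $\theta_v$ now has a monodromy representation $\mu_v\colon G\to\SL(E_v)$, which depends holomorphically on $v\in H\setminus\{0\}$.

\subsection{Periodicity of the monodromy}

\begin{lemma}\label{lem:period}
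There is a vector $v_0\ne 0$ such that $\tr\Ad\mu_{v+v_0}=\tr\Ad\mu_v$ for all $v\ne 0,-v_0$.
\end{lemma}

\begin{proof}
By (M2), (M4) and Lemma \ref{lem:pull}, we may apply Lemma \ref{lem:germ} to the families $a\rho_{\exp(\eps v)}a^{-1}$ and $a\mu_{\eps v}a^{-1}$, with $s=(a,v)$. Fixing a small $\eps\ne 0$, we obtain a ball $O\subset H\setminus\{0\}$ and a holomorphic map $\chi\colon O\to(\C^\times)^n\setminus\{1\}$ such that
\begin{equation}\label{eq:conj}
\text{$\mu_v$ is projectively equivalent to $\rho_{\chi(v)}$, for all $v\in O$.}
\end{equation}

Fix $i$, and pick $\gamma\in G$ mapping to $\phi_i^k$, for some $k\ge 1$. By (M3), for $v\in O$ the characteristic polynomial of $\mu_v(\gamma)$ has the form
\begin{equation}\label{eq:char}
(t-\lambda)^r(t-\lambda')^{m-r},
\end{equation}
with $\lambda/\lambda'=\chi_i(v)^k$. The map sending $(\lambda,\lambda')$ to the polynomial \eqref{eq:char} is finite, and it is injective because $r\ne m-r$. So it is a homeomorphism onto a closed subvariety. By analytic continuation, the characteristic polynomial has the form \eqref{eq:char} for all $v\ne 0$. The functions $\lambda(v)$ and $\lambda'(v)$ are continuous roots of a monic polynomial with holomorphic coefficients, hence they are holomorphic.

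By Hartogs' theorem, $\lambda/\lambda'$ and its inverse extend to entire functions on $H$. By \eqref{eq:growth}, applied to $\gamma^{\pm1}$, we have $|\lambda/\lambda'|\le\exp(C|v|)$. An entire function of exponential type without zeros is the exponential of an affine function. Since this holds for every $i$, we conclude that $\chi=\exp\circ L$ on $O$, for an affine map $L\colon H\to H$.

Extend $\chi$ to $H$ by this formula. Then $\chi$ has a period $v_0\ne 0$. Indeed, the linear part of $L$ either has a kernel, or takes every value in $(2\pi\sqrt{-1}\,\Z)^n$. By \eqref{eq:conj}, the identity $\tr\Ad\mu_v=\tr\Ad\rho_{\chi(v)}$ holds on $O$. It therefore holds on the connected, dense open set where $v\ne 0$ and $\chi(v)\ne 1$. The claim follows by continuity.
\end{proof}

\subsection{The germ at the origin}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
For each $\gamma\in G$, the operator $(\Ad\mu_{\eps v}(\gamma)-1)/\eps$ tends to $\ad\theta_v[\gamma]$ as $\eps\to 0$, uniformly for $|v|=1$. By (M1), the limits act irreducibly on $\fsl(E_v)$. Irreducibility is an open condition and $G$ is finitely generated. Hence $\Ad\mu_v$ is irreducible for all $v$ in a small punctured ball $B^*$ around $0$.

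By Lemma \ref{lem:period}, the representations $\Ad\mu_{v+v_0}$ and $\Ad\mu_v$ have the same character. For $v\in B^*$ they are thus isomorphic, and the intertwiners form a line. These lines form a holomorphic line bundle on $B^*$, namely, the kernel of a bundle map of constant rank. Since $n\ge 3$, we have $H^1(B^*,\mathcal{O})=0$ and $H^2(B^*,\Z)=0$, so this line bundle is trivial.

Shrinking $B^*$, we may assume that the bundle with fibers $\fsl(E_{v+v_0})$ is trivial on $B^*$. It follows that the bundle with fibers $\fsl(E_v)$ has a holomorphic frame $\{\sigma_j\}$ on $B^*$. Consider the function
\[
\Delta(v)=\det\bigl(\tr(\sigma_i(v)\sigma_j(v))\bigr).
\]
It has no zeros on $B^*$. By Hartogs' theorem, it extends across the origin, with $\Delta(0)\ne 0$.

On the other hand, expand $\sigma_j(tv)=\sum_{k\in\Z}\sigma_{j,k}(v)t^k$ in a Laurent series. Each $\sigma_{j,k}$ is a global section of $\fsl(\cE)(k)$ on $\PP(H)$. By (M1), such sections vanish for $k\le 0$. Hence $\sigma_j(tv)\to 0$ as $t\to 0$, and so $\Delta(0)=0$. This is a contradiction.
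\end{proof}

\section{The Magnus representations}\label{sect:magnus}

Let $(\pi,T)$ be either $(\pi_1(\Sigma_g),T_g)$ with $g\ge 3$, or $(F_n,\OA_n)$ with $n\ge 4$. In the first case, put $n=2g$. The standard generators $x_1,\dots,x_n$ of $\pi$ identify $H=H^1(\pi)$ with $\C^n$, and the character group of $\pi$ with $(\C^\times)^n$.

\subsection{Johnson homomorphisms}\label{subsec:johnson}

Let $\phi\in\Aut(\pi)$ act trivially on $H_1(\pi)$. Its \emph{Johnson invariant} $\tau(\phi)\colon H_1(\pi)\to\gr_2(\pi)$ sends $[x]$ to the class of $\phi(x)x^{-1}$. This invariant computes $V=H_1(T)$, as follows.

\smallskip
\emph{Surfaces.} We identify $H$ with its dual by means of the intersection form $\ip{\ }{\ }$. We write $\omega\in\Lambda^2H$ for the invariant element, and $\iota_v$ for contraction with $\ip{v}{\cdot}$. Johnson \cite{J80,J85} proved that $\tau(\phi)$ is given by contraction with an element of $\Lambda^3H$, and that $\tau$ induces an isomorphism
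\[
V\cong\Lambda^3H/(\omega\wedge H)\cong\Lambda^3_0H.
\]
Here $\Lambda^k_0$ denotes the primitive part. It is irreducible, and is spanned by the lines $\Lambda^kY$, with $Y$ isotropic of dimension $k$.

Let $E_v=v^\perp/\C v$, a symplectic space of dimension $m=2g-2$. For a symplectic space $E$, we identify $E\otimes E$ with $\End E$ by $(p\otimes q)(e)=\ip{q}{e}p$, and we set $p\wedge q=p\otimes q-q\otimes p$. Then $\fsl(E)=S^2E\oplus\Lambda^2_0E$, where $S^2E=\fsp(E)$ and $\Lambda^2_0E$ consists of self-adjoint operators. For $x\in\Lambda^3H$, we have $\iota_vx\in\Lambda^2(v^\perp)$. Define
\[
\theta_v(x)=\text{the traceless part of the image of $\iota_vx$ in $\Lambda^2E_v$}.
\]
That image is scalar for $x\in\omega\wedge H$, and is already traceless for $x\in\Lambda^3_0H$. We have $\theta_v(V)=\Lambda^2_0E_v$.

\smallskip
\emph{Free groups.} Here $\tau$ identifies $H_1(\IA_n)$ with $H\otimes\Lambda^2H^*=\Hom(\Lambda^2H,H)$; see \cite{Ka,Pe}. The inner automorphisms span the subspace of \emph{inner} maps $(v,e)\mapsto\ell(v)e-\ell(e)v$, with $\ell\in H^*$. So $V$ is the quotient by this subspace, which we identify with the traceless part $(H\otimes\Lambda^2H^*)_0$. It is irreducible, and is spanned by the tensors $p\otimes a\wedge b$ with $a(p)=b(p)=0$.

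Let $E_v=H/\C v$, of dimension $m=n-1$. Define $\theta_v(x)$ to be the traceless part of the operator induced on $E_v$ by $\iota_vx=x(v,\cdot)$. Again, that operator is scalar for inner $x$, and is traceless for traceless $x$. We have $\theta_v(V)=\fsl(E_v)$.

\smallskip
In both cases, the common kernel of the $\theta_v$ is a proper submodule of $V$, hence zero. The bundle $\cE$ is the null correlation bundle, respectively a twist of the tangent bundle of $\PP(H)$. Both are simple \cite[Ch.~I, \S4]{OSS}. Moreover, $[\Lambda^2_0E,\Lambda^2_0E]$ is a nonzero ideal of $\fsp(E)$ when $\dim E\ge4$, hence equals $\fsp(E)$. Thus (M1) holds.

\subsection{Twisted cohomology}

For a character $\chi\ne 1$, we identify a cocycle $z\in Z^1(\pi,\C_\chi)$ with the vector $(z(x_i))\in H$. The cocycle rule gives
\begin{align}
z(aba^{-1}b^{-1})&=(\chi(a)-1)z(b)-(\chi(b)-1)z(a),\label{eq:comm}\\
z(cxc^{-1})&=\chi(c)z(x)+(1-\chi(x))z(c).\label{eq:inner}
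\end{align}
Automorphisms acting trivially on $H_1(\pi)$ act on $H^1(\pi,\C_\chi)$, by $z\mapsto z\circ\phi^{-1}$. By \eqref{eq:inner}, inner automorphisms act by scalars. We obtain a holomorphic family of projective representations $\rho_\chi$ of $T$, of dimension $m$.

\begin{lemma}\label{lem:magnus}
After normalizing $\tau$ by a nonzero constant, condition {\rm(M2)} holds. Condition {\rm(M3)} holds for $\OA_n$, and for $T_g$ when $g\ge 4$.
\end{lemma}

\begin{proof}
Let $\chi=\exp(\eps v)$. The coboundaries are spanned by the vector $((\chi(x_i)-1)/\eps)_i$, which equals $v$ at $\eps=0$. For the free group, every vector is a cocycle. For the surface group, there is one linear equation. By \eqref{eq:comm}, after division by $\eps$ it specializes to $\ip{v}{z}=0$ at $\eps=0$. Thus the spaces $H^1(\pi,\C_\chi)$ extend to a holomorphic bundle across $\eps=0$, with fiber $E_v$.

A cocycle is additive on $[\pi,\pi]$. Writing $\phi(x_i)=(\phi(x_i)x_i^{-1})x_i$ and using \eqref{eq:comm}, we find
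\[
z(\phi(x_i))=z(x_i)+\eps\,(v\wedge z)\bigl(\tau(\phi)[x_i]\bigr)+O(\eps^2).
\]
Up to a universal nonzero constant, the coefficient of $\eps$ is the operator $\iota_v\tau(\phi)$ applied to $z$. This proves (M2).

For the free group, conjugate one generator $x_j\ne x_i$ by $x_i$, and fix the others. By \eqref{eq:inner}, this automorphism or its inverse satisfies (M3), with $r=1$.

For the surface, take a bounding pair of curves in the class $[x_i]$, cutting $\Sigma_g$ into pieces of genera $1$ and $g-2$. If $\chi_i\ne 1$, the twisted cohomology of both curves vanishes. So $H^1(\Sigma_g,\C_\chi)$ is the direct sum of the twisted cohomology groups of the two pieces, of dimensions $2$ and $m-2$. The bounding pair map is the identity on both pieces, and its lift to the local system acts over them by scalars with ratio $\chi_i^{\pm1}$. Hence this map or its inverse satisfies (M3) with $r=2$, first for $\chi_i\ne 1$, and then for all $\chi\ne 1$ by continuity.
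\end{proof}

\subsection{Abelian subspaces}\label{subsec:abelian}

We call a subspace of $V$ \emph{special} if it has the form $\Lambda^3L$ with $L\subset H$ isotropic (for surfaces), or $L\otimes\Lambda^2L^\perp$ with $L\subset H$ arbitrary (for free groups).

\begin{lemma}\label{lem:special}
If $W$ is special, then $\Lambda^2W\subseteq R(T)$.
\end{lemma}

\begin{proof}
The bracket $\Lambda^2V\to\gr_2(T)$ is equivariant for $\Sp(H)$, respectively $\GL(H)$. By Hain \cite[\S10]{H97}, for $g\ge 3$ the module $\gr_2(T_g)$ is the sum of the trivial module and the irreducible module of highest weight $(2,2)$. We may assume $L$ is Lagrangian. Let $\C^\times$ act with weight $1$ on $L$, and with weight $-1$ on a Lagrangian complement. Then $\Lambda^2W$ has weight $6$, while the weights on $\gr_2(T_g)$ are at most $4$.

By Pettet \cite{Pe}, the module $\gr_2(\IA_n)$ embeds in $H\otimes(H^*)^{\otimes 3}$. Let $\C^\times$ act with weight $1$ on $L$, and trivially on a complement. Then $\Lambda^2W$ has weight $2$, while the weights on $\gr_2(\OA_n)$ are at most $1$.
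\end{proof}

Consequently, $Z(T,\theta_v)$ is contained in the space $Z_v$ of all linear maps $\delta\colon V\to\fsl(E_v)$ such that
\begin{equation}\label{eq:zv}
[\theta_vx,\delta y]+[\delta x,\theta_vy]=0\quad\text{whenever $x$ and $y$ lie in a common special subspace.}
\end{equation}
We also set
\[
\fa=\{D\in\End V\mid \theta_v\circ D\in Z_v\text{ for all }v\ne 0\}.
\]
This is a submodule of $\End V$. It contains $\fa_0=\C\id\oplus\,\fsp(H)$, respectively $\fa_0=\C\id\oplus\,\fsl(H)$. In the next two sections, we bound $\dim Z_v$ and show that $\fa=\fa_0$.

\subsection{A counting device}

Let $\mathbf{G}$ be a connected reductive group, and let $U(\lambda)$ be the irreducible module with highest weight $\lambda$. Let $y$ be a highest weight vector, and let $P$ be the stabilizer of $\C y$. Consider a $P$-submodule $Q$ of a $\mathbf{G}$-module $U'$. If the composition factors of $Q$ have lowest weights $\nu_1,\dots,\nu_k$, we call the $\lambda-\nu_i$ the \emph{test weights} of $Q$.

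\begin{lemma}\label{lem:bw}
The module of linear maps $f\colon U(\lambda)\to U'$ such that $f(ay)\in aQ$ for all $a\in\mathbf{G}$ embeds in $\bigoplus U(\lambda-\nu_i)^*$, the sum being taken over the dominant test weights.
\end{lemma}

\begin{proof}
Such a map gives a section of the homogeneous bundle on $\mathbf{G}/P$ with fiber $Q\otimes(\C y)^*$, and is determined by this section. Filter the bundle by a composition series. By the Borel--Weil theorem \cite{Bo}, the sections of the $i$th quotient form the module $U(\lambda-\nu_i)^*$ if $\lambda-\nu_i$ is dominant, and vanish otherwise.
\end{proof}

\section{Infinitesimal rigidity for surfaces}\label{sect:surf}

In this section $g\ge 4$, so that $m\ge 6$. Fix $v\ne 0$, choose $w$ with $\ip{v}{w}=1$, and identify $E=E_v$ with $\{v,w\}^\perp$. Set $\fp=\Lambda^2_0E$. Then $\theta_v(w\wedge\beta)=\beta$ for $\beta\in\fp$, and the kernel of $\iota_v$ on $V$ is $\Lambda^3_0E\oplus(v\wedge\fp)$. If $\beta$ spans $\Lambda^2Y$ for an isotropic plane $Y\subset E$, then $\beta$ has image $Y$ and kernel $Y^\perp$.

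We write symplectic weights as sequences of integers, omitting final zeros. A weight is dominant when it is non-increasing and non-negative.

\subsection{The tangent space}

\begin{lemma}\label{lem:top}
Let $\delta\in Z_v$, and set $f(\beta)=\delta(w\wedge\beta)$. Then
\begin{equation}\label{eq:form}
f(\beta)=[A,\beta]+\beta C+\ell(\beta)\id,
\end{equation}
for some $A,C\in\End E$ and $\ell\in\fp^*$. In any such expression, $C$ is a scalar and $\ell=0$.
\end{lemma}

\begin{proof}
Let $Y\subset E$ be an isotropic plane, let $\beta$ span $\Lambda^2Y$, and put $X=f(\beta)$ and $F=Y^\perp/Y$. Let $\beta'$ come from an isotropic plane in $Y^\perp$. By \eqref{eq:zv},
\begin{equation}\label{eq:bb}
[\beta',X]=[\beta,f(\beta')],
\end{equation}
and the right-hand side maps $Y^\perp$ into $Y$. Taking $\beta'=y\wedge u$, we get
\[
\ip{y}{Xe}\,u+\ip{u}{e}\,Xy\in Y\quad\text{for all $y\in Y$ and $u,e\in Y^\perp$}.
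\]
Given $e$, we may choose $u\notin Y$ orthogonal to $e$. Hence $X$ preserves $Y^\perp$. Choosing next $\ip{u}{e}\ne 0$, we see that $X$ preserves $Y$. The map induced on $F$ commutes with $\Lambda^2_0F$, by \eqref{eq:bb}. It is therefore a scalar if $\dim F\ge 4$.

Let $Q$ be the space of endomorphisms of $E$ with these properties. Its graded pieces and their test weights, for $\lambda=(1,1)$, are as follows.
\[
\begin{array}{l|l}
\End Y\ \text{ and }\ \End(E/Y^\perp) & (2),\ (1,1),\ \text{for each of the two}\\
\C\id_F & (1,1)\\
S^2F,\ \text{present only if $\dim F=2$} & (1,1,2)\\
\Hom(F,Y)\ \text{ and }\ \Hom(E/Y^\perp,F) & (1,0,1),\ \text{for each of the two}\\
\Hom(E/Y^\perp,Y)=Y\otimes Y & (1,-1),\ (0)
\end{array}
\]
By Lemma \ref{lem:bw}, the maps $\fp\to\End E$ satisfying these conditions for all $Y$ form a space of dimension at most
\[
2\dim S^2E+3\dim\fp+1=2m^2+\dim\fp-1.
\]
All maps $\beta\mapsto A\beta+\beta B+\ell(\beta)\id$ belong to this space. Suppose such a map is zero. Looking at $F$, we get $\ell=0$. Then $A$ preserves every isotropic plane, so $A$ is a scalar, and $B=-A$. Thus these maps fill the space, which proves \eqref{eq:form}.

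Substituting \eqref{eq:form} into \eqref{eq:bb}, and using $\beta\beta'=\beta'\beta=0$, we obtain
\begin{equation}\label{eq:bcb}
\beta C\beta'=\beta'C\beta.
\end{equation}
Take $\beta=y\wedge u$ and $\beta'=y\wedge u'$, where $y,u,u'$ is a basis of an isotropic subspace. The coefficient of $y\otimes u'$ in \eqref{eq:bcb} gives $\ip{u}{Cy}=0$. Hence $Cy\in\C y$ for all $y$, and $C$ is a scalar. Taking traces gives $\ell=0$.
\end{proof}

\begin{lemma}\label{lem:mid}
Let $Y\subset v^\perp$ be an isotropic $3$-space with $v\notin Y$, and let $\overline{Y}$ be its image in $E_v$. Then $\delta(\Lambda^3Y)\subseteq\overline{Y}\otimes\overline{Y}$, for all $\delta\in Z_v$.
\end{lemma}

\begin{proof}
The statement does not involve $w$, so we may choose $w\perp Y$. Then $Y\subset E$. Let $X\in\delta(\Lambda^3Y)$. Since $\theta_v(\Lambda^3Y)=0$, equation \eqref{eq:zv} says that $X$ commutes with every $\beta$ coming from an isotropic plane in $Y^\perp\subset E$. So $X$ preserves these planes. Every line in $Y^\perp$ is an intersection of two of them, hence $X$ acts on $Y^\perp$ by a scalar $c$.

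Now $\beta(X-c)=(X-c)\beta=0$ for all such $\beta$, so the image of $X-c$ lies in $Y$. Thus $X-c\in Y\otimes Y$. Taking traces gives $c=0$.
\end{proof}

\begin{lemma}\label{lem:dimsurf}
We have $\dim Z_v\le m^2+m+1=m^2-1+2g$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:top}, the restrictions to $w\wedge\fp$ of the elements of $Z_v$ form a space of dimension at most $m^2$. For the restrictions to $\Lambda^3_0E$, Lemma \ref{lem:mid} gives the test weights $(1,1,-1)$ and $(1)$. So these form a space of dimension at most $m$.

Next, let $\beta$ span $\Lambda^2Y$, for an isotropic plane $Y\subset E$, and let $u\in Y^\perp\setminus Y$ be a vector of $E$. Since $v\wedge\beta=(u+v)\wedge\beta-u\wedge\beta$, Lemma \ref{lem:mid} gives $\delta(v\wedge\beta)\in(Y+\C u)^{\otimes 2}$. Varying $u$, we get $\delta(v\wedge\beta)\in Y\otimes Y$. The test weights are $(1,-1)$ and $(0)$. So the restrictions to $v\wedge\fp$ form a space of dimension at most $1$.

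It remains to show that $\delta=0$ if all three restrictions vanish. In that case there is a linear map $\eta\colon E\to\fsl(E)$ such that $\delta(x)=\eta(e)$ whenever $\iota_vx=\beta+v\wedge e$, with $\beta\in\fp$ and $e\in E$. Let $y,u,u'$ be a basis of an isotropic subspace of $E$. Choose $w'$ orthogonal to $y$, $u$ and $u'+v$, with $\ip{v}{w'}=1$. Applying \eqref{eq:zv} to $w'\wedge y\wedge u$ and $w'\wedge y\wedge(u'+v)$, we find that
\[
[\,y\wedge u,\ \eta(y)\,]=0\quad\text{for all $u\in y^\perp$}.
\]
So $\eta(y)$ preserves every plane between $\C y$ and $y^\perp$. It therefore preserves the flag $\C y\subset y^\perp\subset E$, and acts by a scalar on each of the three quotients. The operator $y\wedge u$ induces nonzero maps $E/y^\perp\to y^\perp/\C y\to\C y$. Hence the three scalars are equal, and they vanish because the trace does.

The endomorphisms which are strictly triangular for this flag have test weights $(0,1)$, $(0,1)$ and $(-1)$. None of these is dominant, so $\eta=0$.
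\end{proof}

\subsection{Symmetries}

\begin{lemma}\label{lem:symsurf}
We have $\fa=\C\id\oplus\,\fsp(H)$.
\end{lemma}

\begin{proof}
Let $D\in\fa$, let $Y\subset H$ be an isotropic $3$-space, and let $z\in D(\Lambda^3Y)\subset\Lambda^3_0H$. For $v\in Y^\perp\setminus Y$, Lemma \ref{lem:mid} gives $\iota_vz\in\Lambda^2Y+v\wedge H$. By continuity,
\begin{equation}\label{eq:vz}
v\wedge\iota_vz\in\Lambda^2Y\wedge H\quad\text{for all $v\in Y^\perp$}.
\end{equation}
Write $H=Y\oplus F\oplus Y'$, where $Y^\perp=Y\oplus F$, and $Y'$ is isotropic and orthogonal to $F$. Decompose $z=\sum z_k$, with $z_k\in\Lambda^{3-k}Y\otimes\Lambda^k(F\oplus Y')$. For $v=p+u$, with $p\in Y$ and $u\in F$, condition \eqref{eq:vz} reads
\[
u\wedge\iota_vz_3=0,\qquad p\wedge\iota_vz_3+u\wedge\iota_vz_2=0.
\]

Setting $u=0$ gives $\iota_pz_3=0$, so $z_3\in\Lambda^3F$. Setting $p=0$ shows that $z_3$ and $z_2$ are $\Sp(F)$-invariant, since the operators $u\wedge\iota_u$ span $\fsp(F)$. Hence $z_3=0$. The second equation now gives $u\wedge\iota_pz_2=0$ for all $u$ and $p$. As $\dim F\ge 2$, we get $\iota_pz_2=0$. Thus $z_2$ is an invariant element of $Y\otimes\Lambda^2F$, and so
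\[
z\in\Lambda^2Y\wedge H+\omega\wedge Y.
\]

Let $Q_Y$ be the image of $\Lambda^2Y\wedge H$ in $V=\Lambda^3H/(\omega\wedge H)$. Let $\fb$ be the module of all $D\in\End V$ such that $D(\Lambda^3Y)\subseteq Q_Y$ for every $Y$. We have shown that $\fa_0\subseteq\fa\subseteq\fb$. The test weights of $Q_Y$ are among $(0)$, $(1,0,0,1)$, $(2)$ and $(1,1)$, each taken once. By Lemma \ref{lem:bw}, the module $\fb/\fa_0$ is zero or irreducible. So it is enough to show that $\fa\ne\fb$.

Take a nonzero $A\in\fp$, extended by zero on $v$ and $w$. Let $D$ be the map $\Lambda^3_0H\to\Lambda^3H\to V$ given by the action of $A$ as a derivation. Clearly $D\in\fb$. Since $A$ is self-adjoint, $\theta_vD(w\wedge\beta)$ is the traceless part of $A\beta+\beta A=[A,\beta]+2\beta A$. By Lemma \ref{lem:top}, we have $D\notin\fa$.
\end{proof}

\section{Infinitesimal rigidity for free groups}\label{sect:free}

In this section $n\ge 4$, so that $m\ge 3$. Fix $v\ne 0$, choose $w\in H^*$ with $w(v)=1$, and identify $E=E_v$ with $\ker w$, and $E^*$ with $v^\perp$. We embed $\fsl(E)$ in $V$ by $p\otimes b\mapsto p\otimes w\wedge b$. This is a right inverse to $\theta_v$. The kernel of $\iota_v$ on $V$ is
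\[
(E\otimes\Lambda^2E^*)_0\oplus(v\otimes\Lambda^2E^*).
\]
We write weights in terms of the weights $e_1,e_2,\dots$ of the standard module.

\subsection{The tangent space}

\begin{lemma}\label{lem:free}
Let $\delta\in Z_v$.
\begin{enumerate}
\item\label{f1} The restriction $f$ of $\delta$ to $\fsl(E)$ has the form \eqref{eq:form}. In any such expression, $C$ is a scalar and $\ell=0$.
\item\label{f2} Let $Y\subset v^\perp$ be a plane, and let $p\in H\setminus\C v$ be killed by $Y$, with image $\bar p\in E_v$. Then $\delta(p\otimes\Lambda^2Y)\subseteq\bar p\otimes Y$.
\item\label{f3} $\delta$ vanishes on $v\otimes\Lambda^2E^*$.
\end{enumerate}
Furthermore, $\dim Z_v\le m^2+m=m^2-1+n$.
\end{lemma}

\begin{proof}
\eqref{f1} Let $\beta=p\otimes b$ be nonzero, with $b(p)=0$. Put $X=f(\beta)$ and $F=\ker b/\C p$. Equation \eqref{eq:bb} holds for all $\beta'=p'\otimes b'$ such that $b$ and $b'$ kill $p$ and $p'$. Its right-hand side maps $\ker b$ into $\C p$. Taking $\beta'=p\otimes b'$ shows that $X$ preserves $\C p$. Taking $\beta'=p'\otimes b$ shows that $X$ preserves $\ker b$. The map induced on $F$ commutes with $\fsl(F)$, so it is a scalar.

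The resulting test weights are $e_1-e_m$ (three times), $e_2-e_m$, $e_1-e_{m-1}$ and $0$. Lemma \ref{lem:bw} gives the bound $3(m^2-1)+1$. As in Lemma \ref{lem:top}, this is the dimension of the space of maps $A\beta+\beta B+\ell(\beta)\id$. Hence \eqref{eq:form} and \eqref{eq:bcb} hold. For $\beta'=p'\otimes b$, the latter reads $b(Cp')\,p=b(Cp)\,p'$. So $b(Cp)=0$ whenever $b(p)=0$, and $C$ is a scalar. Taking traces gives $\ell=0$.

\eqref{f2} We may choose $w$ so that $p\in E$. By \eqref{eq:zv}, an element $X\in\delta(p\otimes\Lambda^2Y)$ commutes with $p'\otimes b'$, for all $p'\in Y^\perp\subset E$ and all $b'$ killing $p$ and $p'$. So $X$ acts on $Y^\perp$ by a scalar $c$. Taking $p'=p$, we see that the image of $X-c$ lies in $\C p$. Thus $X-c\in p\otimes Y$, and $c=0$ by taking traces.

\eqref{f3} Writing $v=(p+v)-p$, we infer from \eqref{f2} that $\delta(v\otimes\Lambda^2Y)\subseteq Y^\perp\otimes Y$. The only test weight is $-e_{m-2}-e_m$, which is not dominant.

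We now count dimensions. The restrictions to $\fsl(E)$ form a space of dimension at most $m^2$. For the restrictions to $(E\otimes\Lambda^2E^*)_0$, part \eqref{f2} gives the test weight $-e_m$, hence the bound $m$.

Suppose both restrictions vanish. Then there is a linear map $\eta\colon E^*\to\fsl(E)$ such that $\delta(x)=\eta(b)$ whenever $\iota_vx=\beta+v\otimes b$, with $\beta\in\fsl(E)$. Let $p,p'\in\ker b\subset E$ be independent. Choose $w'\in H^*$ killing $p$ and $p'+v$, with $w'(v)=1$. Applying \eqref{eq:zv} to $p\otimes w'\wedge b$ and $(p'+v)\otimes w'\wedge b$, we find that $\eta(b)$ commutes with $p\otimes b$, for all $p\in\ker b$. As in \eqref{f2}, it follows that $\eta(b)\in(\ker b)\otimes b$. The test weight $-e_{m-1}$ is not dominant, so $\delta=0$.
\end{proof}

\subsection{Symmetries}

\begin{lemma}\label{lem:symfree}
We have $\fa=\C\id\oplus\,\fsl(H)$.
\end{lemma}

\begin{proof}
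Let $D\in\fa$, let $Y\subset H^*$ be a plane, and let $0\ne p\in Y^\perp$. View an element $z\in D(p\otimes\Lambda^2Y)$ as a traceless map $\Lambda^2H\to H$. For $v\in Y^\perp\setminus\C p$, Lemma \ref{lem:free}\eqref{f2} gives
\[
z(v,H)\subseteq\C v+\C p,\qquad z(v,Y^\perp)\subseteq\C v.
\]
Lemma \ref{lem:free}\eqref{f3}, with $v=p$, gives $z(p,H)\subseteq\C p$.

By skew-symmetry, $z$ vanishes on $\Lambda^2Y^\perp$. Moreover, $z(\cdot,e)$ acts on $Y^\perp/\C p$ by a scalar $\ell(e)$, where $\ell\in Y$. Adding the inner map attached to $\ell$, we obtain a map which vanishes on $\Lambda^2Y^\perp$ and sends $Y^\perp\wedge H$ into $\C p$. In other words, $z$ lies in the image in $V$ of
\[
H\otimes\Lambda^2Y+p\otimes(Y\wedge H^*).
\]

Let $\fb$ be the module of all $D$ with this property, for all $p$ and $Y$. The test weights are among $0$, $e_1-e_{n-2}$, $e_2-e_n$ and $e_1-e_n$ (twice). So $\fb/\fa_0$ is zero or irreducible.

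Take a nonzero $A\in\fsl(E)$, extended by $Av=0$, and let $D(x)$ be the class of $A\circ x$. Then $D\in\fb$. On $\fsl(E)$, the map $\theta_v\circ D$ sends $\beta$ to the traceless part of $A\beta=[A,\beta]+\beta A$. By Lemma \ref{lem:free}\eqref{f1}, we have $D\notin\fa$. Hence $\fa=\fa_0$.
\end{proof}

\section{Proofs of the main results}\label{sect:proofs}

\subsection{Genus or rank at least four}

\begin{lemma}\label{lem:idem}
For $g\ge 3$ and for $n\ge 4$, the only idempotents in $\fa_0$ are $0$ and $\id$.
\end{lemma}

\begin{proof}
Let $A$ in $\fsp(H)$ or $\fsl(H)$ act semisimply on $V$, with at most two eigenvalues. Then $A$ is semisimple, and we must show that $A=0$.

In the symplectic case, let $\pm a_i$ be the eigenvalues of $A$ on $H$. Its eigenvalues on $V$ are the $\pm a_i$ and the $\pm a_i\pm a_j\pm a_k$, with distinct indices. They lie in a set $\{\pm c\}$. So $a_i=\pm c$ for all $i$, and $3c$ is an eigenvalue. Hence $c=0$.

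In the linear case, the eigenvalues on $V$ are the $-a_i$ and the $a_k-a_i-a_j$, with distinct indices. If $A\ne 0$, the $a_i$ take exactly two values, and we may assume $a_1=a_2\ne a_3$. Then $a_3-2a_1$ is a third eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
By Theorem \ref{thm:obs}, it is enough to check that the Magnus system of \S\ref{sect:magnus} is rigid. Condition (M5) follows from Lemmas \ref{lem:symsurf}, \ref{lem:symfree} and \ref{lem:idem}. The dimension bound in (M4) is given by Lemmas \ref{lem:dimsurf} and \ref{lem:free}.

It remains to verify the immersion property. We use a frame pulled back from $\PP(H)$. Suppose $(A,u)\in\fsl(E_v)\oplus H$ lies in the kernel of the differential at $(1,v)$. Let $y\in V$ be a decomposable element as in Lemma \ref{lem:mid} or Lemma \ref{lem:free}\eqref{f2}. Then $\iota_vy=0$, and the differential, evaluated on $y$, is the image of $\iota_uy$ in $\End E_v$. If $u\notin\C v$, we can choose $y$ so that this image is nonzero. Hence $u=cv$, and
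\[
c\,\theta_v(x)+[A,\theta_v(x)]=0\quad\text{for all $x\in V$}.
\]
Multiplying by $\theta_v(x)$ and taking traces gives $c=0$, since the trace form does not vanish on $\theta_v(V)$. Then $A=0$, by (M1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
In case (1), let $k$ be the total number of punctures and boundary components. The kernel $N$ is the fundamental group of a configuration space of $k$ points on $\Sigma_g$, some of them equipped with a tangent vector. By \cite[\S\S2--3]{H97}, we have $b_1(N)=2gk$ and $b_1(G)=b_1(T_g)+2gk$. So $H_1(N,\Q)$ injects into $H_1(G,\Q)$.

In case (2), Putman \cite{Pu} proved that the subgroup has the same first Betti number as $T_g$. In case (3), the injectivity hypothesis is clear. Thus Theorem \ref{thm:ext} applies in each case.
\end{proof}

\subsection{Genus three}

For $g=3$ there are no quadratic relations, and we use cubic ones instead. Here $\dim V=14$, and $V$ carries an invariant symplectic form, with dual element $\Omega\in\Lambda^2V$. As $\Sp(H)$-modules,
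\begin{equation}\label{eq:g3}
S^2V=\fsp(H)\oplus U(2,2,2),\qquad\Lambda^2V=\C\Omega\oplus U(2,2).
\end{equation}
Write $\gr(T_3)=\LL(V)/J$, where $\LL(V)$ is the free Lie algebra. Hain's computation of $\gr_2$, recalled in Lemma \ref{lem:special}, shows that $J_2=0$. The first assertion of the next lemma is also due to Hain \cite{H97,H15}.

\begin{lemma}\label{lem:three}
We have $J_3\ne 0$, and the stabilizer of $J_3$ in $\End V$ is $\fa_0$.
\end{lemma}

\begin{proof}
Let $t\in\gr_2(T_3)=\Lambda^2V$ be the class of the Dehn twist about the boundary of the first handle. This twist conjugates the two generators of that handle by their commutator, and fixes the other generators. Let $v'$ be the component of $v$ in the cohomology of the handle. By \eqref{eq:bch}, \eqref{eq:comm} and \eqref{eq:inner}, the Lie algebra map extending $\theta_v$ sends $t$ to $\pm v'\otimes v'$. This is nonzero in $\fsl(E_v)$ when $v'\notin\C v$. The same map sends $\Omega$ to an $\Sp(E_v)$-invariant element, hence to $0$. Thus $t\notin\C\Omega$.

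The twist commutes with a bounding pair map, whose class $x\in V$ is nonzero. So $[x,t]\in J_3$. We claim that $[x,t]\notin[V,\Omega]$ in $\LL(V)$. Otherwise,
\[
x\otimes t-t\otimes x=x'\otimes\Omega-\Omega\otimes x'
\]
for some $x'$. Contracting the first factor with a nonzero functional which kills $x$ and $x'$, we get $x'=cx$. Then $[x,t-c\Omega]=0$ in a free Lie algebra, which forces $t=c\Omega$. This proves the claim, and in particular $J_3\ne 0$.

Suppose the stabilizer of $J_3$ is larger than $\fa_0$. By \eqref{eq:g3}, it contains $S^2V$ or $\Lambda^2_0V$. Being a Lie algebra, it contains $\fsp(V)$ in either case. As an $\fsp(V)$-module, $\LL_3(V)$ is the sum of $[V,\Omega]$ and the irreducible module of traceless Lie elements, which is not isomorphic to $V$. By the claim, $J_3$ contains the latter.

Hence $[y,[y,y']]\in J_3$ whenever $y$ and $y'$ are orthogonal in $V$. This applies to $y=w\wedge\beta$ and $y'=w\wedge\beta'$, in the notation of \S\ref{sect:surf}. Applying $\theta_v$, we get $[\beta,[\beta,\beta']]=0$ for all $\beta,\beta'\in\Lambda^2_0E$. Taking $\beta$ nonzero and diagonalizable, we see that $\beta$ commutes with $\Lambda^2_0E$. This contradicts (M1).
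\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The groups $T_0$, $T_1$, $\IA_1$, $\OA_1$ and $\OA_2$ are trivial, and $\IA_2\cong F_2$ is the fundamental group of $\C\setminus\{0,1\}$. The groups $T_2$ and $\IA_3$ are not finitely presented \cite{MM,KM}. Neither is $\OA_3$, since $\IA_3$ is an extension of it by $F_3$.

For $g\ge 4$ and $n\ge 4$, Theorem \ref{thm:ext} applies to $T_g$ and $\OA_n$. It also applies to $\IA_n$, because $H_1(F_n)$ injects into $H_1(\IA_n)$, by \S\ref{subsec:johnson}.

Finally, suppose $T_3=\pi_1(M)$, with $M$ quasi-K\"ahler. By Morgan and Hain \cite{Mo,H87}, the Lie algebra $\gr(T_3)$ carries a mixed Hodge structure extending the one on $H_1(M)$. So the two idempotents used in Lemma \ref{lem:tate} preserve $J_3$. By Lemmas \ref{lem:three} and \ref{lem:idem}, they are scalars, and hence $H^1(M)=I^{1,1}$.

The algebra of logarithmic forms has zero differential. Its inclusion into the de Rham algebra of $M$ is now an isomorphism on $H^1$, and is injective on $H^2$. Therefore $T_3$ is $1$-formal, and so $J$ is generated by $J_2$; see \cite{S77}. This is impossible, since $J_2=0$ and $J_3\ne 0$.
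\end{proof}

\end{document}
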